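\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathsf{T}}

\title{Locality of All Constraint Satisfaction Problems\\ from Quasirandom Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
High dimensional expanders serve as sparse substitutes for the complete complex. Tests for direct products, direct sums and list agreement have been moved to bounded degree complexes one at a time, each by its own argument. We show that all such tests can be moved at once. For every arity, alphabet size and $\delta>0$ there are bounded degree high dimensional expanders on which the optimum of \emph{every} constraint satisfaction problem is within $\delta$ of its average optimum on a top face. Hence soundness bounds for the complete complex carry over with additive loss $\delta$, at every acceptance probability.

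This property is governed by the fundamental group. For the thick quotients of buildings that we consider, it holds when the fundamental group has no nontrivial unitary representation of small dimension, and it fails when there is one.

As applications we obtain a counting lemma for arbitrary subgraphs of certain bounded degree expanders, a coboundary test that is sound in the low acceptance regime, and a constant query estimator for the distance from list agreement. We also obtain, for every $k$, a derandomized test for $k$-direct-sums with at most six queries and soundness independent of $k$.
\end{abstract}

\section{Introduction}

\paragraph{Derandomized testing} concerns encodings of the following kind. Each of $n$ points carries a label, and for each set of $k$ points the encoding stores a function of their labels. Storing the labels themselves gives the direct product code, and storing their sum gives the direct sum code. Storing the restrictions of $l$ labelings as an unordered list gives list agreement. When all $k$-sets are used these encodings have good tests, but their length is $\binom nk$. Dinur and Kaufman~\cite{DK17} proposed keeping only the $O(n)$ faces of a bounded degree high dimensional expander.

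A top face of such a complex is a small complete complex, so any dense test can be run inside a random top face. The test then certifies that the word is explained by some labeling \emph{of that face}. The hard part is to glue these unrelated labelings into one. Gotlib and Kaufman~\cite{GK22} saw that for list agreement this is a question about covering spaces, and answered it using coboundary expansion. Their idea is an ingredient of the low acceptance direct product tests of~\cite{BM24,DD24a,BLM24,DDL24}. These gluing arguments depend on the encoding, and they use the fact that the local explanations form a short list.

\paragraph{Local complexes} We ask for a gluing statement that does not mention the encoding. A \emph{constraint system} gives each $k$-vertex face a payoff in $[0,1]$ that depends on the labels of its vertices. Its \emph{value} is the largest average payoff of a labeling.

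\begin{definition}[Locality, informal. For formal see Definition~\ref{def:local}]
A complex is $(k,s,\delta)$-local if, for every constraint system of arity $k$ with $s$ labels, the value on the whole complex is within $\delta$ of the average value on a top face.
\end{definition}

Agreement of a word with any of the codes above is the value of a constraint system. So on a local complex every dense test for such a code keeps its soundness (Corollary~\ref{cor:transfer}).

\paragraph{Locality compared to expansion} A disjoint union of simplices is local but does not expand, and codes built on it do not amplify distance. An expander need not be local. For example, a connected double cover of a high dimensional expander defines equations $g(x)+g(y)=c_{xy}$ over $\mathbb F_2$. They can be solved on every face, but only about half of them can be satisfied together. Our main theorem gives both properties with bounded degree.

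\begin{theorem}[Main Theorem. For the general criterion see Theorem~\ref{thm:main}]\label{thm:intro}
Let $k,s\ge2$ and $\delta,\lambda\in(0,1)$, and let $D\ge Ck^4(\ln s)^2/\delta^4$, where $C$ is an absolute constant. There is an infinite family of $(D-1)$-dimensional complexes of bounded degree that are $\lambda$-local spectral expanders and are $(k,s,\delta)$-local.
\end{theorem}

Here local spectral expansion is one-sided. The complexes are $D$-partite and have the stronger mixing property of Definition~\ref{def:mixing}. The degree depends on $k,s,\delta,\lambda,D$, and we do not try to optimize it.

\paragraph{Conditions under which locality is possible} Following Gowers~\cite{Gow08}, call a group \emph{$M$-quasirandom} if it has no nontrivial unitary representation of dimension at most $M$. Our complexes come from quotients of thick buildings. We show that such a complex is local if its fundamental group is $64k^2s^{2k}/\delta^2$-quasirandom. Conversely, a nontrivial representation of dimension $m$ produces a Boolean constraint system whose local and global values differ by about $1/m$ (Proposition~\ref{prop:converse}). Thus the obstructions to gluing are the small representations of the fundamental group. Small covers are a special case.

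\paragraph{Counting in a bounded degree graph} The counting lemma of dense graph theory says that graphs which are close in cut norm have similar subgraph counts. Its versions for subgraphs of pseudorandom and random hosts~\cite{CFZ14,CGSS14} need degree polynomial in the number of vertices. We obtain expanding hosts of constant degree.

\begin{theorem}[Counting Lemma, informal. For formal see Corollary~\ref{cor:counting}]
In a local complex, two subgraphs of the underlying graph that are close in cut norm have nearly the same densities of small graphs inside faces.
\end{theorem}

Locality also shows that a $1$-cochain which satisfies a $\gamma$ fraction of the triangles agrees with a coboundary on a $\gamma-\delta$ fraction of the edges (Corollary~\ref{cor:triangle}). This is coboundary expansion in the low acceptance regime.

\paragraph{Direct sum testing} The test of~\cite{GK22} handles both parities of $k$. It makes $3(k+1)$ queries, and its soundness bound deteriorates with $k$. On our complexes neither dependence on $k$ is needed, and the additive error disappears as well.

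\begin{theorem}[Direct Sums, informal. For formal see Theorem~\ref{thm:ds}]
For every $k$ there are bounded degree high dimensional expanders with a test for $k$-direct-sums that makes at most six queries. Its rejection probability is at least an absolute constant times the distance.
\end{theorem}

\subsection{Proof Strategy}

The near optimal labelings of a face need not form a short list. If each vertex carries a unit vector, they may be the roundings of these vectors by all hyperplanes. So we do not try to match local solutions. We match the linear spaces that control them.

In a dense system, a payoff function is an integral operator with few large eigenvalues. A labeling matters only through its projections on the corresponding eigenspaces. We show that the eigenspaces of overlapping local views are nearly isomorphic, in a canonical way. This gives an orthogonal matrix for each overlap, and these matrices nearly satisfy the cocycle condition. They play the role that near covers play in~\cite{GK22}.

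We correct the matrices to an exact cocycle. This cocycle is a small representation of the fundamental group, so it is trivial. The local eigenfunctions can therefore be written in a common basis, and they become restrictions of global functions. The level sets of these functions form one partition of the vertices that is regular in almost every local view. There are boundedly many labelings that are constant on its parts, and by expansion each of them has about the same payoff in most views.

\subsection{Related Work}

The closest work is the line described above. Dinur and Meshulam~\cite{DM22} related near covers to non-abelian cohomology, and Gotlib and Kaufman~\cite{GK22} applied this to lists. Dikstein and Dinur~\cite{DD24a} and Bafna and Minzer~\cite{BM24} reduced low acceptance direct product testing to coboundary expansion. Bounded degree examples were given in~\cite{BLM24,DDL24}; for recent developments see~\cite{HR26,DOV26}. Those theorems concern the direct product code, and their obstructions are finite covers. To our knowledge, locality for general constraint systems was not known for any family of bounded degree expanders.

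For dense systems, estimating the value from a sample goes back to~\cite{GGR98,AFKK03}, and regular partitions of the kind we use go back to Frieze and Kannan~\cite{FK99}. Alev, Jeronimo and Tulsiani~\cite{AJT19} approximate the value on high dimensional expanders by a global semidefinite program. For counting in sparse hosts see also~\cite{Con26,CC26}. Direct sum tests were studied in~\cite{KL14,DDGKS17,DK17,GK19,GK22}.

We borrow several tools. Treating faces as vertices follows the faces complex of~\cite{DD24a}. Filling loops inside apartments is the cone method of~\cite{Gro10,LMM16}. The quaternionic lattices are those used in~\cite{DGLT20,BLM24,DDL24}, although we need different subgroups of them. Theorem~\ref{thm:flat} is related to the Frobenius stability theorem of~\cite{DGLT20}; here we need constants that do not depend on the size of the complex. Appendix~\ref{app:dense} uses correlation rounding~\cite{BRS11,RT12,MR17}.

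\subsection{Paper Organisation}

Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:scaffold} introduces scaffolds, which carry the local views. Section~\ref{sec:flat} corrects near cocycles, Section~\ref{sec:partition} builds the global partition, and Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:converse} shows that quasirandomness is necessary, and Section~\ref{sec:apps} gives the applications. Appendix~\ref{app:exist} constructs scaffolds, and Appendix~\ref{app:dense} proves a sampling lemma for dense systems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Simplicial Complexes}

Unless stated otherwise, complexes are finite and pure, with a probability distribution of full support on their top faces. A \emph{$k$-set} is a face with $k$ vertices. A random $k$-set is a uniform subset of a random top face, and its vertices are ordered at random when an order is needed. The link of a face carries the conditional distribution. The \emph{degree} is the largest number of top faces through a vertex.

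A complex is \emph{partite} if its vertices are colored so that each top face has one vertex of each color. The \emph{type} of a face is its set of colors. For a top face $\tau$, write $\tau_S$ for its subface of type $S$.

\begin{definition}[Mixing]\label{def:mixing}
A partite complex is $\lambda$-mixing if the following holds. Let $\rho$ be a face, possibly empty, and let $S,T$ be disjoint sets of colors that do not occur in $\rho$. For a random top face $\tau\supseteq\rho$ and every function $f$ with values in a Hilbert space,
\[
\E\norm{\E[f(\tau_T)\mid\tau_S]-\E f(\tau_T)}^2\le\lambda^2\,\E\norm{f(\tau_T)}^2 .
\]
\end{definition}

Equivalently, in every link the bipartite graph between faces of types $S$ and $T$ has second singular value at most $\lambda$. By convexity the inequality also holds when $S$ and $T$ are chosen at random, independently, from disjoint pools of colors.

In a $\lambda$-mixing complex, the graph spanned by any two or more colors of a link has second eigenvalue at most $\lambda$. In particular the complex is a $\lambda$-local spectral expander. We always assume $\lambda\le1/2$, which gives the first of the following facts. The second follows by splitting a second moment into a squared mean and a variance.

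\begin{fact}\label{fact:mix}
In a $\lambda$-mixing complex:
\begin{enumerate}
\item[(a)] If $xy$ is a random edge of the subcomplex spanned by three colors of a link, then $\E\norm{f(x)-\E f}^2\le\E\norm{f(x)-f(y)}^2$.
\item[(b)] In the setting of Definition~\ref{def:mixing}, if $0\le f\le B$ then $\E\big[\E[f\mid\tau_S]^2\big]\le(\E f)^2+\lambda^2B\,\E f$.
\end{enumerate}
\end{fact}

\subsection{On Constraint Systems and Their Values}

Let $\Sigma$ be a set of $s$ labels. A \emph{constraint system} $\Phi$ of arity $k$ on $X$ consists of a function $\Phi_e:\Sigma^e\to[0,1]$ for every $k$-set $e$. Its value is
\[
\val(\Phi)=\max_{g:X(0)\to\Sigma}\ \E_e\Phi_e(g|_e).
\]
For a top face $\sigma$, define $\val(\Phi\mid\sigma)$ in the same way, with $e$ a uniform $k$-subset of $\sigma$. Restricting an optimal labeling shows that $\val(\Phi)\le\E_\sigma\val(\Phi\mid\sigma)$.

\begin{definition}[Locality]\label{def:local}
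$X$ is $(k,s,\delta)$-local if every constraint system of arity $k$ with $s$ labels satisfies
\[
\val(\Phi)\ge\E_\sigma\val(\Phi\mid\sigma)-\delta .
\]
\end{definition}

\subsection{Connections and Coboundary Expansion}

For matrices and operators $\norm{\cdot}$ is the unnormalized Hilbert--Schmidt norm. A \emph{connection} of rank $m$ assigns to each oriented edge a matrix $U_{xy}\in O(m)$, with $U_{yx}=U_{xy}^\T$. Its \emph{defect} is
\[
\df(U)=\E\norm{U_{xy}U_{yy'}-U_{xy'}}^2,
\]
where $xyy'$ is a random triangle. The connection is \emph{flat} if its defect is zero. It is \emph{trivial} if $U_{xy}=g_xg_y^\T$ for some $g_x\in O(m)$.

A flat connection on a connected complex defines a representation of the fundamental group, and it is trivial exactly when this representation is. So if the fundamental group is $M$-quasirandom, all flat connections of rank at most $M$ are trivial.

\begin{definition}[Orthogonal coboundary expansion]
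A $2$-dimensional complex is $L$-filling if for every connection $U$, of any rank $m$, there are $g_x\in O(m)$ with $\E\norm{g_x-U_{xy}g_y}^2\le L\df(U)$.
\end{definition}

\section{The Scaffold of a Complex}\label{sec:scaffold}

We add auxiliary vertices to $X$. Each of them sees a complete multipartite piece of $X$, and these pieces are our local views.

\begin{definition}[Scaffold]\label{def:scaffold}
Let $X$ be a $D$-partite complex. A $(\lambda,L,M)$-scaffold for $X$, where $L\ge1$, is a partite complex $W$ with the $D$ \emph{main} colors of $X$ and six \emph{auxiliary} colors, split into two triples $I$ and $J$. The main colors span $X$, with its distribution. Write $a_1,\dots,a_D$ for the main vertices of a random top face, and $Y^I,Y^J$ for the subcomplexes spanned by $I$ and by $J$. We require:
\begin{enumerate}
\item[(S1)] $W$ is $\lambda$-mixing.
\item[(S2)] Fix a vertex $x$ of $Y^I$, and let $y$ be the random neighbor of $x$ of a given other color in $I$. One can write $y=(y_1,\dots,y_D)$ so that, given $x$, the pairs $(y_j,a_j)$ are independent.
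\item[(S3)] For each vertex of $Y^I$ the $J$-colored part of its link is $L$-filling, and the same holds with $I$ and $J$ exchanged.
\item[(S4)] The fundamental group of $Y^I$ is $M$-quasirandom.
\end{enumerate}
\end{definition}

By (S1), $X$ is $\lambda$-mixing and $Y^I$ is connected. By (S2), the vertices $a_1,\dots,a_D$ are independent given $x$, and also given $x,y$. From now on $x,y,y'$ are the $I$-vertices of a random top face of $W$ and $z,w,w'$ are its $J$-vertices. Each triple is in an independent random order.

\begin{theorem}[Scaffolds exist]\label{thm:exist}
For all $D\ge3$ and $M$ there is $L$ such that the following holds. For every $\lambda>0$ there is an infinite family of bounded degree $D$-partite complexes, with uniform distribution on top faces, that have $(\lambda,L,M)$-scaffolds.
\end{theorem}

The proof is in Appendix~\ref{app:exist}. The order of quantifiers matters: $\lambda$ may be chosen after $L$.

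\section{On the Near Flat Connections of a Scaffold}\label{sec:flat}

In this section we correct a connection of small defect to a flat one. The constants in $O(\cdot)$ are absolute.

\begin{theorem}\label{thm:flat}
There is an absolute $c>0$ such that the following holds for every $W$ satisfying (S1) and (S3). Let $U$ be a connection of rank $m$ and defect $\varepsilon$ on $Y^I$, with $\varepsilon+m\lambda^2\le c/L^2$. Then there is a flat connection $V$ on $Y^I$ with $\E\norm{U_{xy}-V_{xy}}^2=O(L\varepsilon)$.
\end{theorem}

We trivialize $U$ in the link of each $J$-vertex and compare the trivializations. The resulting connection on $Y^J$ has an error of second order.

\begin{lemma}\label{lem:step}
Under the same assumptions there are a connection $U'$ on $Y^J$ with $\df(U')\le\varepsilon/2$, and matrices $g^z_x\in O(m)$, such that
\[
\E\norm{g^z_x-U_{xy}g^z_y}^2\le L\varepsilon
\qquad\text{and}\qquad
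\E\norm{g^z_xU'_{zw}-g^w_x}^2=O(L\varepsilon).
\]
\end{lemma}

\begin{proof}
Put $\kappa=L^2(\varepsilon+m\lambda^2)\le c$. Let $\varepsilon_z$ be the defect of $U$ in the link of $z$. By (S3) there are $g^z_x$ with
\[
e_z:=\E\big[\norm{g^z_x-U_{xy}g^z_y}^2\bigm| z\big]\le L\varepsilon_z .
\]
This gives the first bound. Let $e_{z,w}$ be the same expectation conditioned on both $z$ and $w$. All the squared norms involved are at most $4m$. So Fact~\ref{fact:mix}(b) gives $\E\varepsilon_z^2\le\varepsilon^2+4m\lambda^2\varepsilon$, and then
\[
\E e_{z,w}^2\le\E e_z^2+4m\lambda^2L\varepsilon=O(\kappa\varepsilon).
\]
Define
\[
h^{zw}_x=(g^z_x)^\T g^w_x,\quad H_{zw}=\E[h^{zw}_x\mid z,w],\quad d^{zw}_x=h^{zw}_x-H_{zw},\quad v_{zw}=\E\big[\norm{d^{zw}_x}^2\bigm|z,w\big].
\]
Since $U_{xy}$ is orthogonal,
$\norm{h^{zw}_x-h^{zw}_y}\le\norm{g^z_x-U_{xy}g^z_y}+\norm{g^w_x-U_{xy}g^w_y}$.
Fact~\ref{fact:mix}(a) in the link of $zw$ gives $v_{zw}\le2e_{z,w}+2e_{w,z}$. Hence
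\begin{equation}\label{eq:v}
\E v_{zw}\le4L\varepsilon,\qquad \E v_{zw}^2=O(\kappa\varepsilon).
\end{equation}
The exact identity $h^{zw}_xh^{ww'}_x=h^{zw'}_x$ expands to
\[
H_{zw'}-H_{zw}H_{ww'}=d^{zw}_xH_{ww'}+H_{zw}d^{ww'}_x-d^{zw'}_x+d^{zw}_xd^{ww'}_x .
\]
Average this over $x$, given $z,w,w'$. The matrices $H$ are contractions, and each $d$ has mean zero given its own edge. By mixing, the three linear terms therefore have mean square $O(\lambda^2L\varepsilon)$. The last term has norm at most
$\frac12\E[\,\|d^{zw}_x\|^2+\|d^{ww'}_x\|^2\mid z,w,w']$.
By~\eqref{eq:v} and Fact~\ref{fact:mix}(b), this has mean square $O(\kappa\varepsilon)$. So
\[
\E\norm{H_{zw'}-H_{zw}H_{ww'}}^2=O(\kappa\varepsilon).
\]
Let $U'_{zw}$ be an orthogonal polar factor of $H_{zw}$, chosen with $U'_{wz}=(U'_{zw})^\T$. We have $1-H_{zw}^\T H_{zw}=\E[(d^{zw}_x)^\T d^{zw}_x\mid z,w]$, so
\[
\norm{U'_{zw}-H_{zw}}\le\norm{1-H_{zw}^\T H_{zw}}\le v_{zw}.
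\]
By~\eqref{eq:v}, $\df(U')=O(\kappa\varepsilon)$, which is at most $\varepsilon/2$ for small $c$. Finally,
$\norm{g^z_xU'_{zw}-g^w_x}=\norm{U'_{zw}-h^{zw}_x}\le v_{zw}+\norm{d^{zw}_x}$,
which gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Apply Lemma~\ref{lem:step} to $U$, and then to $U'$ with $I$ and $J$ exchanged. We get a connection $U''$ on $Y^I$ of defect at most $\varepsilon/4$, and matrices $\tilde g^x_z$. Write $\approx$ for equality up to mean square error $O(L\varepsilon)$. Then
\[
g^z_x\approx U_{xy}g^z_y,\qquad g^z_xU'_{zw}\approx g^w_x,\qquad
\tilde g^x_z\approx U'_{zw}\tilde g^x_w,\qquad \tilde g^x_zU''_{xy}\approx\tilde g^y_z .
\]
Put $b_{x,z}=g^z_x\tilde g^x_z$. The middle two relations give $b_{x,z}\approx b_{x,w}$. By Fact~\ref{fact:mix}(a) in the link of $x$, one of these matrices, call it $b_x$, satisfies $b_x\approx b_{x,z}$. The outer two relations give $U_{xy}b_{y,z}\approx b_{x,z}U''_{xy}$. Thus $b_xU''_{xy}b_y^\T\approx U_{xy}$, and the left side is a connection of defect at most $\varepsilon/4$.

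Now iterate. The $i$-th step moves the connection by $O(2^{-i}\sqrt{L\varepsilon})$ in $L^2$. The limit exists, is flat, and is within the required distance.
\end{proof}

\section{Local Eigenspaces Imply a Global Partition}\label{sec:partition}

Fix a main color $j$ and a nonempty set $T$ of other main colors. Write $a=a_j$ and $b=(a_i)_{i\in T}$. Let $F(a,b)\in[-1,1]$ be any function on the faces of type $\{j\}\cup T$.

Fix $\theta\in(0,1/2)$, and assume that $W$ is a $(\lambda,L,M)$-scaffold with $M\ge1/\theta$. In this section $o(1)$ is a quantity that tends to zero with $\lambda$ when $\theta$ and $L$ are fixed, uniformly in $W$ and $F$.

\begin{proposition}[Global regular partition]\label{prop:partition}
The vertices of color $j$ have a partition, into a number of parts bounded in terms of $\theta$, such that the following holds for all but an $o(1)$ fraction of $x$. If $u(a),v(b)\in[-1,1]$, and $u$ has mean zero on every part under the distribution of $a$ given $x$, then
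\[
\big|\E[F(a,b)u(a)v(b)\mid x]\big|\le2\sqrt\theta .
\]
\end{proposition}

The point is that the partition does not depend on $x$, although $u$ and $v$ may.

Let $\rho$ be a vertex or an edge of $Y^I$, and let $\mu_\rho$ be the distribution of $a$ given $\rho$. Let $Q_\rho$ be the integral operator on $L^2(\mu_\rho)$ with kernel
\[
Q_\rho(a,a')=\E_b[F(a,b)F(a',b)\mid\rho].
\]
It is well defined by (S2). It is positive semidefinite and has trace at most $1$. For an operator $K$ on $L^2(\mu_x)$, write $K|_{xy}$ for the operator on $L^2(\mu_{xy})$ with the same kernel.

Put $\gamma=\sqrt\lambda$. Each $Q_x$ has at most $1/\theta$ eigenvalues above $\theta$. By averaging we can fix $t\in[\theta,2\theta]$ such that $Q_x$ has an eigenvalue in $(t,t+\gamma)$ with probability at most $\gamma/\theta^2$. Call $x$ \emph{good} if it has no such eigenvalue. Let $f$ be $0$ below $t$, $1$ above $t+\gamma$, and linear in between.

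\begin{lemma}[Eigenspaces restrict]\label{lem:restrict}
We have $\E\norm{f(Q_{xy})-f(Q_x)|_{xy}}^2=o(1)$. Moreover, the kernel of $f(Q_x)$ is bounded by $1/\theta$.
\end{lemma}

\begin{proof}
Recall that an $\ell$-Lipschitz real function is $\ell$-Lipschitz on symmetric matrices in the Hilbert--Schmidt norm.

We first change the distribution of $b$. By (S2), given $x$, the measure $\mu_{xy}$ depends only on $y_j$. The distribution of $b$ depends only on $(y_i)_{i\in T}$, which is independent of $y_j$. So we may fix $x,a,a'$ and apply mixing in the link of $x$ to the function $b\mapsto F(a,b)F(a',b)$. This gives $\E\norm{Q_{xy}-Q_x|_{xy}}^2\le\lambda^2$, and hence
\begin{equation}\label{eq:first}
\E\norm{f(Q_{xy})-f(Q_x|_{xy})}^2\le\lambda^2/\gamma^2=\lambda .
\end{equation}
We now change the distribution of $a$. Fix $x$, and view $\xi(a)=F(a,\cdot)$ as a vector in $L^2$ of the distribution of $b$ given $x$. Then $|\xi(a)|\le1$ and $Q_x(a,a')=\langle\xi(a),\xi(a')\rangle$. For $\rho\in\{x,xy\}$ put $C_\rho=\E[\xi(a)\otimes\xi(a)\mid\rho]$. Mixing gives $\E\norm{C_{xy}-C_x}^2\le\lambda^2$.

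Let $h(r)=f(r)/r$, with $h(0)=0$. For every operator $\Xi$ we have $f(\Xi^*\Xi)=\Xi^*h(\Xi\Xi^*)\Xi$. So the kernels of $f(Q_x)$ and $f(Q_x|_{xy})$ are, respectively,
\[
\langle\xi(a),h(C_x)\xi(a')\rangle\qquad\text{and}\qquad\langle\xi(a),h(C_{xy})\xi(a')\rangle .
\]
The first is bounded by $\max h\le1/\theta$. They differ pointwise by at most $\norm{h(C_{xy})-h(C_x)}$. The Lipschitz constant of $h$ is at most $1/(\gamma\theta)+1/\theta^2$, so this difference has mean square $o(1)$. Together with~\eqref{eq:first}, this proves the lemma.
\end{proof}

For good $x$, the operator $f(Q_x)$ is a projection of some rank $m_x\le1/\theta$. Choose an orthonormal basis of its range, and let $\varphi_x(a)\in\R^{m_x}$ list the values of the basis functions at $a$. The kernel of $f(Q_x)$ is then $\langle\varphi_x(a),\varphi_x(a')\rangle$. In particular $|\varphi_x(a)|^2\le1/\theta$, and $\E[\varphi_x\varphi_x^\T\mid x]=1$. For $x$ that is not good put $m_x=0$. By mixing in the link of $x$,
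\begin{equation}\label{eq:cov}
\E\norm{\E[\varphi_x\varphi_x^\T\mid\rho]-1}^2\le\lambda^2/\theta^2\qquad\text{for }\rho=xy\text{ and for }\rho=xyy' .
\end{equation}

\begin{lemma}[Eigenspaces form a near flat connection]\label{lem:connection}
There is $m\le1/\theta$ such that all but an $o(1)$ fraction of $x$ are good and have $m_x=m$. Redefine $\varphi_x=0\in\R^m$ for the remaining $x$. Then there is a connection $U$ of rank $m$ on $Y^I$ with
\[
\E|\varphi_x(a)-U_{xy}\varphi_y(a)|^2=o(1)\qquad\text{and}\qquad\df(U)=o(1).
\]
\end{lemma}

\begin{proof}
For an edge $xy$ with good endpoints, let $A$, $A'$ and $N$ be the expectations given $x,y$ of $\varphi_x\varphi_x^\T$, $\varphi_y\varphi_y^\T$ and $\varphi_x\varphi_y^\T$. Then
\[
\norm{f(Q_x)|_{xy}-f(Q_y)|_{xy}}^2=\norm A^2+\norm{A'}^2-2\norm N^2 .
\]
Apply Lemma~\ref{lem:restrict} to both endpoints, together with~\eqref{eq:cov} and Markov's inequality. For all but an $o(1)$ fraction of edges, both endpoints are good, $A$ and $A'$ are $o(1)$-close to the identity, and
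\[
m_x+m_y-2\norm N^2=o(1).
\]
For such an edge, Cauchy--Schwarz bounds the singular values of $N$ by $1+o(1)$. There are $\min(m_x,m_y)$ of them. So $m_x=m_y$, and all of them equal $1+o(1)$. If $U_{xy}$ is the polar factor of $N$, then
\[
\E\big[|\varphi_x-U_{xy}\varphi_y|^2\bigm|x,y\big]=\tr A+\tr A'-2\tr(U_{xy}^\T N)=o(1).
\]
Apply Fact~\ref{fact:mix}(a) on $Y^I$ to the indicator vector of $m_x$. It shows that a single value $m$ has probability $1-o(1)$. Keep $U_{xy}$ on the edges above that have $m_x=m$, and put $U_{xy}=1$ on the others. The functions $\varphi_x$ are bounded, so the first estimate follows.

For a triangle put $P=U_{xy}U_{yy'}U_{y'x}$. Using the first estimate three times gives $\E|(P-1)\varphi_x(a)|^2=o(1)$. By~\eqref{eq:cov} with $\rho=xyy'$, the left side equals $\E\norm{P-1}^2+o(1)=\df(U)+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
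By Lemma~\ref{lem:connection} and Theorem~\ref{thm:flat}, $U$ is $o(1)$-close to a flat connection. By (S4) this connection is trivial, say $g_xg_y^\T$. Replace $\varphi_x$ by $g_x^\T\varphi_x$, which only changes the orthonormal basis. Then $\E|\varphi_x(a)-\varphi_y(a)|^2=o(1)$.

Define $\varphi(a)=\E[\varphi_x(a)\mid a]$. Fact~\ref{fact:mix}(a) in the link of $a$ gives $\E|\varphi_x(a)-\varphi(a)|^2=o(1)$. Split the ball of radius $\theta^{-1/2}$ in $\R^m$ into boundedly many cells of diameter at most $\sqrt\theta$. Partition the vertices according to the cell that contains $\varphi(a)$, and let $\bar\varphi(a)$ be a fixed point of that cell.

All but an $o(1)$ fraction of $x$ are good, have $m_x=m$, and satisfy $\E[|\varphi_x-\bar\varphi|^2\mid x]\le2\theta$. Take such an $x$ and a function $u$ as in the statement. Then $\E[u\bar\varphi\mid x]=0$. So the projection of $u$ on the range of $f(Q_x)$ has squared norm
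\[
\big|\E[u\varphi_x\mid x]\big|^2=\big|\E[u(\varphi_x-\bar\varphi)\mid x]\big|^2\le2\theta .
\]
The eigenvalues of $Q_x$ are at most $1$ on this range and at most $t\le2\theta$ on its complement. Hence $\langle u,Q_xu\rangle\le4\theta$. Since $a$ and $b$ are independent given $x$, Cauchy--Schwarz gives $|\E[Fuv\mid x]|^2\le\langle u,Q_xu\rangle$.
\end{proof}

\section{Proving Locality}\label{sec:main}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $k,s\ge2$ and $\delta\in(0,1)$. Let $D\ge Ck^4(\ln s)^2/\delta^4$ and $M=64k^2s^{2k}/\delta^2$. For every $L$ there is $\lambda_0>0$ such that every $D$-partite complex with a $(\lambda,L,M)$-scaffold, $\lambda\le\lambda_0$, is $(k,s,\delta)$-local.
\end{theorem}

Theorem~\ref{thm:intro} follows from this and Theorem~\ref{thm:exist}.

\begin{proof}
Here $o(1)$ may also depend on $k,s,D$. Let $\Phi$ be a constraint system. Let $\val(\Phi\mid x)$ be its value when the random $k$-set is conditioned on the auxiliary vertex $x$. Given $x$, the vertices of a top face $\sigma$ of $X$ are independent. So Lemma~\ref{lem:dense} gives, for $C$ large enough,
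\begin{equation}\label{eq:dense}
\E_\sigma\val(\Phi\mid\sigma)\le\E_x\val(\Phi\mid x)+\delta/2 .
\end{equation}
Put $\theta=1/M$. For each set $S$ of $k$ main colors and each $\alpha\in\Sigma^S$, let $F_{S,\alpha}(e)=\Phi_e(\alpha)$ on the faces $e$ of type $S$. Apply Proposition~\ref{prop:partition} to every $F_{S,\alpha}$ and every $j\in S$. Let $\mathcal P$ be the common refinement of the resulting partitions, so that each part has a single color. The number of parts is bounded in terms of $k,s,D,\theta$. For all but an $o(1)$ fraction of $x$, all the conclusions hold together.

Fix such an $x$ and a labeling $g$ that attains $\val(\Phi\mid x)$. Let $u_c$ be the indicator of the vertices with label $c$. Then
\[
\val(\Phi\mid x)=\E_S\sum_{\alpha\in\Sigma^S}\E\Big[F_{S,\alpha}(a_S)\prod_{j\in S}u_{\alpha_j}(a_j)\Bigm|x\Big].
\]
Let $\bar u_c$ be the average of $u_c$ on each part of $\mathcal P$, with respect to the distribution given $x$. Replace the factors $u$ by $\bar u$ one at a time. By Proposition~\ref{prop:partition}, the total change is at most $ks^k\cdot2\sqrt\theta=\delta/4$.

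Now give each part a random label, independently, with probabilities $\bar u_c$. A $k$-set meets $k$ different parts, so the new expression is the expected payoff of this random labeling. Hence some labeling that is constant on the parts has payoff at least $\val(\Phi\mid x)-\delta/4$ given $x$.

There are $s^{|\mathcal P|}$ such labelings, and this collection does not depend on $x$. By mixing, the payoff of each of them given $x$ differs from its global payoff by at most $\lambda$ in $L^2$. Therefore
\[
\E_x\val(\Phi\mid x)\le\val(\Phi)+\lambda s^{|\mathcal P|/2}+\delta/4+o(1).
\]
For small $\lambda$ the right side is at most $\val(\Phi)+\delta/2$. Combine this with~\eqref{eq:dense}.
\end{proof}

\section{On the Quasirandomness Assumption}\label{sec:converse}

We show that small representations always obstruct locality. This includes characters of large prime order, whose associated covers have large degree.

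\begin{proposition}\label{prop:converse}
Let $X$ be a connected complex of dimension at least $2$ whose vertex links have second eigenvalue at most $\lambda\le1/2$. Suppose $\pi_1(X)$ has a nontrivial unitary representation of dimension $m$. Then $X$ is not $(2,2,\delta)$-local for any $\delta<\frac1{2\pi m}-\lambda$.
\end{proposition}

\begin{proof}
There is a nontrivial irreducible orthogonal representation of dimension $n\le2m$. Let $V$ be the corresponding flat connection. For functions $r:X(0)\to\R^n$ put $(Ar)_x=\E[V_{xy}r_y\mid x]$. There is no invariant vector, so $1$ is not an eigenvalue of $A$.

We recall \.Zuk's argument~\cite{Zuk03}. Apply the spectral gap of the link of $x$ to the function $y\mapsto V_{xy}r_y$, and average over $x$. By flatness this gives
\[
\langle r,(1-A^2)r\rangle\le\langle r,(1-A)r\rangle/(1-\lambda).
\]
So all eigenvalues of $A$ are at most $\lambda/(1-\lambda)\le2\lambda$.

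Choose independent uniform unit vectors $v_x\in\R^n$. For labels $g(x)\in\{\pm1\}$, give the edge $xy$ the payoff
\[
\tfrac12+\tfrac12g(x)g(y)\langle v_x,V_{xy}v_y\rangle .
\]
Taking $r_x=g(x)v_x$ shows that the value is at most $\frac12+\lambda$.

On a top face $V$ is trivial, so we may assume $V=1$ there. Label each vertex by the sign of the first coordinate of its vector. The expected absolute value of this coordinate is at least $\sqrt{2/(\pi n)}$. So the expected payoff is at least $\frac12+\frac1{\pi n}$. Some choice of the vectors makes the average local value at least this large.
\end{proof}

In Appendix~\ref{app:exist}, conditions (S1)--(S3) hold for every lattice that moves all vertices far enough, and $X$ and $Y^I$ have the same fundamental group. So for these complexes, once $D$ and the thickness are large, Theorem~\ref{thm:main} and Proposition~\ref{prop:converse} characterize locality. For fixed $k$ and $s$, the two bounds on the dimension of a representation are $O(1/\delta^2)$ and $\Omega(1/\delta)$.

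\section{Testing Using Locality}\label{sec:apps}

Throughout this section the top faces of $X$ have $D$ vertices.

\subsection{Transferring Dense Tests}

A \emph{word} $F$ stores a symbol at each $k$-set. Fix any rule that gives a score in $[0,1]$ to a symbol and a labeling of its $k$-set by $\Sigma$. The \emph{agreement} of $F$ is the best average score of a labeling of the vertices.

\begin{corollary}\label{cor:transfer}
Let $\psi$ be convex. Suppose a test on the complete complex with $D$ vertices has the property that every word accepted with probability $p$ has agreement at least $\psi(p)$. Run the test inside a random top face of a $(k,|\Sigma|,\delta)$-local complex. Then every word accepted with probability $p$ has agreement at least $\psi(p)-\delta$.
\end{corollary}

\begin{proof}
Agreement is the value of a constraint system. Apply locality and Jensen's inequality.
\end{proof}

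\begin{corollary}[The triangle test]\label{cor:triangle}
Let $X$ be $(2,s,\delta)$-local and let $G$ be a group of order at most $s$. Suppose a $1$-cochain $f$ with coefficients in $G$ satisfies $f(x,y)f(y,z)f(z,x)=1$ on a $\gamma$ fraction of the triangles. Then $f$ agrees with a coboundary on at least a $\gamma-\delta$ fraction of the edges.
\end{corollary}

\begin{proof}
In a top face choose a random vertex $z$. Put $g(z)=1$ and $g(x)=f(x,z)$ for $x\ne z$. Then $f(x,y)=g(x)g(y)^{-1}$ whenever $z\in\{x,y\}$ or the triangle $xyz$ is satisfied. So Corollary~\ref{cor:transfer} applies with $\psi(p)=p$.
\end{proof}

For $G=\mathbb F_2$ this analyzes the test of Kaufman and Lubotzky~\cite{KL14} at acceptance probabilities just above $1/2$.

Next suppose each $k$-set stores a list of $l$ Boolean functions on its vertices. The \emph{distance from list agreement}~\cite{GK22} is the smallest fraction of list entries that must be changed so that, for some $l$ global functions, every list consists of their restrictions in some order.

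\begin{corollary}[List agreement]
On a $(k,2^l,\delta)$-local complex, reading the lists in $O(1/\delta^2)$ random top faces estimates the distance from list agreement to within $2\delta$, with probability at least $2/3$. No assumption on the lists is needed.
\end{corollary}

\begin{proof}
Label a vertex by the values of the $l$ global functions. Score a list by the fraction of its entries that match, under the best ordering. The distance is one minus the agreement. Now use locality and Chebyshev's inequality.
\end{proof}

\subsection{Counting in a Bounded Degree Graph}

For a function $f$ on oriented edges, the \emph{cut norm} is $\norm f_\square=\max_{u,v}\E f(x,y)u(x)v(y)$, where $u,v:X(0)\to[-1,1]$ and $xy$ is a random edge.

\begin{corollary}[Counting lemma]\label{cor:counting}
Let $X$ be $(2,4,\delta)$-local, and let $H$ be a simple graph on $\{1,\dots,h\}$ with $h\le D$. Let $(x_1,\dots,x_h)$ be a random ordered $h$-set of $X$. For any functions $f_{ij}$ from oriented edges to $[-1,1]$,
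\[
\Big|\E\prod_{ij\in E(H)}f_{ij}(x_i,x_j)\Big|\le\min_{ij\in E(H)}\norm{f_{ij}}_\square+2\delta+\frac{4h}D .
\]
Consequently, the densities of $H$ in two weighted subgraphs $f,f':X(1)\to[0,1]$ differ by at most $|E(H)|\,(\norm{f-f'}_\square+2\delta+4h/D)$.
\end{corollary}

\begin{proof}
The maximum in the cut norm is attained by $\pm1$-valued functions. So $(1+\norm f_\square)/2$ is the value of a constraint system with labels $(u(x),v(x))\in\{\pm1\}^2$. By locality, the average cut norm of $f$ on a top face is at most $\norm f_\square+2\delta$.

Fix an edge $ij$ of $H$, a top face, and all the vertices except $x_i$ and $x_j$. The product takes the form $f_{ij}(x_i,x_j)u(x_i)v(x_j)$. The pair $(x_i,x_j)$ is within total variation distance $2h/D$ of a uniform oriented edge of the face. This proves the first claim. For the second, replace $f$ by $f'$ on one edge of $H$ at a time.
\end{proof}

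\subsection{Testing Direct Sums}

For a set of vertices $G$, let $\chi_G(e)=|e\cap G|\bmod2$. These functions on $k$-sets are the \emph{$k$-direct-sums}. Let $\dist(F)$ be the distance of $F$ from them, and let $\dist_\sigma(F)$ be the same distance inside a top face $\sigma$.

We use the following theorem of David, Dinur, Goldenberg, Kindler and Shinkar~\cite{DDGKS17}. Let $k$ be even, and let $D$ be large in terms of $k$. On the complete complex, choose disjoint sets $P,Q,R$ of size $k/2$ at random, and check that
\[
F(P\cup Q)+F(Q\cup R)+F(R\cup P)=0 .
\]
This test rejects with probability $\Omega(\dist(F))$, with an absolute constant.

\begin{theorem}\label{thm:ds}
There is an absolute $c>0$ such that the following holds for all $k\ge2$. There is an infinite family of bounded degree high dimensional expanders with a test that accepts all $k$-direct-sums and rejects every $F$ with probability at least $c\cdot\dist(F)$. It makes three queries if $k$ is even and at most six if $k$ is odd.
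\end{theorem}

We first remove the additive error from locality.

\begin{lemma}\label{lem:mult}
Let $X$ be $\lambda$-mixing and $(k,2,\frac1{400})$-local. Suppose $\kappa=k^2/D+\lambda$ satisfies $(40000+100k)\kappa\le\frac1{10}$. Then $\E_\sigma\dist_\sigma(F)\ge\dist(F)/3$ for every $F$.
\end{lemma}

\begin{proof}
Put $d=\dist(F)$. If $d\ge\frac1{200}$ the claim follows from locality. Otherwise subtract a closest direct sum, so that $F$ is the indicator of a set $E$ of measure $d$.

Let $p(v)$ be the density of $E$ among the $k$-sets through $v$. Flipping $v$ cannot decrease the distance, so $p(v)\le1/2$. Let $p_\sigma$ be the density of $E$ in $\sigma$, and let $p_\sigma(v)$ be its density among the $k$-subsets of $\sigma$ through $v$.

Given one $k$-subset of $\sigma$, an independent one meets it with probability at most $k^2/D$. Applying mixing to the disjoint pairs gives $\E p_\sigma^2\le d^2+\kappa d$. The same argument in the link of $v$ bounds the variance of $p_\sigma(v)$ by $\kappa p(v)$.

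Define $E_\sigma$ from $E\cap\binom\sigma k$ as follows. Delete the sets that contain a vertex with $p_\sigma(v)>0.6$, and delete everything if $p_\sigma>0.01$. By Chebyshev's inequality, the expected density deleted is at most $(100k+40000)\kappa d\le d/10$.

Write $|\cdot|$ for density in $\binom\sigma k$. We claim that $E_\sigma$ has distance at least $|E_\sigma|/2$ from the direct sums on $\sigma$. Let $\chi_G$ be a closest one, so $|\chi_G|\le2|E_\sigma|\le0.02$. Let $r$ be the fraction of the vertices of $\sigma$ that lie in $G$. The density $|\chi_G|$ is within $k^2/D$ of $(1-(1-2r)^k)/2$. So $kr\le0.1$, possibly after complementing $G$ when $k$ is even, which does not change $\chi_G$.

Counting the sets that meet $G$ exactly once gives $|\chi_G|\ge kr-k^2r^2\ge0.9kr$. On the other hand, $|E_\sigma\cap\chi_G|\le0.6kr$. Thus $|\chi_G\setminus E_\sigma|\ge|E_\sigma\cap\chi_G|/2$, which proves the claim. It follows that $\E_\sigma\dist_\sigma(F)\ge0.9d/2-d/10\ge d/3$.
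\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Take the complexes of Theorem~\ref{thm:intro}, with $D$ large and $\lambda$ small enough for Lemma~\ref{lem:mult}. It suffices to give a test on the complete complex and run it in a random top face. For even $k$ use the test above.

For odd $k$, a \emph{split value} of a $2k$-set is $F(A)+F(B)$, where $A,B$ is a random partition of it into two $k$-sets. With probability $1/2$, check that two independent split values of a random $2k$-set are equal. Otherwise run the test above with arity $2k$, and answer each query by a split value. Direct sums always pass.

Suppose the rejection probability is $\varepsilon$. Let $F'$ assign to each $2k$-set its more likely split value. A random split value differs from $F'$ with probability at most $2\varepsilon$. So $F'$ fails the test of~\cite{DDGKS17} with probability at most $8\varepsilon$, and is $O(\varepsilon)$-close to some $\chi_G$.

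Hence $F+\chi_G$ takes equal values on all but an $O(\varepsilon)$ fraction of the disjoint pairs $A,B$. The Kneser graph has nontrivial normalized eigenvalues at most $k/(D-k)\le1/2$ in absolute value. So $F+\chi_G$ is $O(\varepsilon)$-close to a constant. For odd $k$ both constants are direct sums.
\end{proof}

\appendix

\section{On the Existence of Scaffolds}\label{app:exist}

We prove Theorem~\ref{thm:exist}. Assume that $M$ is an integer, and put $n=\max(7D,M+2)$. Let $p$ be an odd prime, and let $\mathcal B$ be the Bruhat--Tits building of $\Sp_{2n}(\Q_p)$. Its diagram is a path with nodes $0,\dots,n$, which we call \emph{types}. The group preserves types and is transitive on chambers. We refer to~\cite{Ron89} for buildings.

\subsection{Grouping Types}

Let $\Delta$ be a building or a Coxeter complex, and let $S_1,\dots,S_r$ be disjoint nonempty sets of types. The \emph{grouped complex} $\Delta(S_1,\dots,S_r)$ has the faces of type $S_i$ as its vertices of color $i$. Each chamber $c$ gives it a top face $t(c)$. When $\Delta$ is finite, we use the distribution of $t(c)$ for uniform $c$.

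\begin{lemma}\label{lem:sc}
For $r\ge3$ the grouped complex is connected and simply connected.
\end{lemma}

\begin{proof}
Adjacent chambers give top faces that differ in at most one vertex, so galleries map to paths. The chambers that contain a given face are connected by galleries. Hence the complex is connected, and every loop is homotopic to the image of a closed gallery.

By Tits's theorem~\cite[Theorem 4.3]{Ron89}, closed galleries are generated by those that lie in residues of rank two. The two types of such a residue miss some $S_i$. So its image lies in the star of a vertex of color $i$, which is contractible.
\end{proof}

\begin{lemma}\label{lem:fill}
There is $L=L(n)$, independent of $p$, such that the following holds. If $\Delta$ is the link of a nonempty face of $\mathcal B$, then every grouped complex $\Delta(S_1,S_2,S_3)$ is $L$-filling.
\end{lemma}

\begin{proof}
The link $\Delta$ is a finite spherical building. Fix a chamber $c$ and a vertex $o$ of $t(c)$. For each vertex $x$ of the grouped complex, choose a shortest gallery from $c$ to a chamber containing $x$. It gives a path $P_x$ from $o$ to $x$, of length bounded in terms of $n$. By convexity, the gallery lies in every apartment that contains $c$ and $x$.

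For an edge $xy$, some apartment contains $c$ and $x\cup y$. So the loop formed by $P_x$, $xy$ and $P_y$ lies in the grouped complex of that apartment. This is one of finitely many finite complexes, given $n$, and it is simply connected by Lemma~\ref{lem:sc}. Hence the loop is a product of at most $L_0(n)$ conjugates of triangle boundaries.

The type-preserving automorphisms of $\Delta$ are transitive on chambers. Let $\beta$ be a uniformly random one. Given a connection $U$, let $g_{\beta x}$ be the transport along $\beta P_x$. Then $\norm{g_{\beta x}-U_{\beta x,\beta y}g_{\beta y}}$ is at most the sum of the errors of $U$ on at most $L_0$ triangles. Each of these triangles is uniformly distributed, so the mean square is at most $L_0^2\df(U)$. Average over $xy$ and fix a good $\beta$.
\end{proof}

\subsection{Quasirandom Lattices}

\begin{lemma}\label{lem:lattice}
There are $M$-quasirandom cocompact lattices $\Gamma<\Sp_{2n}(\Q_p)$, of arbitrarily large covolume, in which every nontrivial element moves every vertex of $\mathcal B$ to distance more than $4$.
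\end{lemma}

\begin{proof}
Let $\mathbb G$ be the unitary group of the standard Hermitian form in $n$ variables over the rational Hamilton quaternions. The group $\mathbb G(\R)$ is compact, and $\mathbb G(\Z_\ell)\cong\Sp_{2n}(\Z_\ell)$ for odd primes $\ell$. The group $\Gamma_0=\mathbb G(\Z[1/p])$ is a cocompact lattice in $\Sp_{2n}(\Q_p)$. We use three known facts.
\begin{enumerate}
\item[(i)] Every noncentral normal subgroup of $\Gamma_0$ has finite index (the normal subgroup theorem~\cite{Mar91}).
\item[(ii)] A complex representation of a finite index subgroup of $\Gamma_0$ agrees, on a further finite index subgroup, with an algebraic representation of $\mathbb G$ (superrigidity~\cite{Mar91}). So it has finite image if its dimension is less than $2n$.
\item[(iii)] The profinite completion of $\Gamma_0$ is $\prod_{\ell\ne p}\mathbb G(\Z_\ell)$. This is strong approximation together with the congruence subgroup property~\cite{Rap89,Tom89,PR96}, as used in~\cite{BLM24,DDL24}.
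\end{enumerate}
For profinite groups, quasirandomness refers to continuous representations. It passes to quotients, and to groups generated by $M$-quasirandom subgroups.

The permutation matrices give a copy of the alternating group $A_n$ in $\Gamma_0$. It is $M$-quasirandom, since its smallest nontrivial representation has dimension $n-1$. Its normal closure is therefore $M$-quasirandom, and has finite index by (i). By (iii), the closure of this subgroup in the completion is open. So for all large distinct primes $\ell_1,\ell_2$ it has the form
\[
\Sp_{2n}(\Z_{\ell_1})\times\Sp_{2n}(\Z_{\ell_2})\times K,
\]
where $K$ is $M$-quasirandom.

The group $\SL_2(\Z_\ell)$ is $M$-quasirandom for $\ell>2M+1$. Indeed, an elementary matrix is conjugate to its $u^2$-th power for every unit $u$. So if it acts nontrivially, it has at least $(\ell-1)/2$ distinct eigenvalues. Elementary matrices generate the group.

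Let $H_1\cong\SL_2(\Z_{\ell_1})$ act on one hyperbolic plane and fix its complement. Let $H_2\cong\SL_2(\Z_{\ell_2})$ act diagonally on $n$ orthogonal hyperbolic planes. Let $N_i$ be the kernel of reduction modulo $\ell_i$ in $\Sp_{2n}(\Z_{\ell_i})$, and let $K_i$ be the closed normal closure of $H_i$ in $H_iN_i$. Then $K_i$ is $M$-quasirandom. It is open, because its Lie algebra is a nonzero ideal of a simple Lie algebra.

Put $\Gamma=\Gamma_0\cap(K_1\times K_2\times K)$. Its profinite completion is $K_1\times K_2\times K$. By (ii), $\Gamma$ is $M$-quasirandom. Its index tends to infinity with $\ell_1$.

Only finitely many conjugacy classes of $\Gamma_0$ move some vertex to distance at most $4$. Suppose an element of one of these classes lies in $\Gamma$, and let $P(\zeta)$ be its reduced characteristic polynomial. Modulo $\ell_1$, $P$ is divisible by $(\zeta-1)^{2n-2}$. Modulo $\ell_2$, $P$ has the form $(\zeta^2-c\zeta+1)^n$, where $c$ is determined by the trace. There are finitely many possible $P$, so for large $\ell_1,\ell_2$ both statements hold over $\Q$. They force $P=(\zeta-1)^{2n}$. Elements of the compact group $\mathbb G(\R)$ are semisimple, so the element is trivial.
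\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Take $\Gamma$ from Lemma~\ref{lem:lattice}. Then $\Gamma\backslash\mathcal B$ is a finite partite simplicial complex, and its nonempty faces have the same links as in $\mathcal B$. Form its grouped complex $W$ as follows. The main colors are the single types $0,7,\dots,7(D-1)$. For $i=1,\dots,6$, the $i$-th auxiliary color is the set
\[
S_i=\{i,\ 7+i,\ \dots,\ 7(D-2)+i\}.
\]
Let $X$ be the part spanned by the main colors. Its degree is bounded in terms of $n$ and $p$. Its top faces have equal weight, and their number is unbounded as $\Gamma$ varies.

(S1) The one-dimensional links of $\mathcal B$ are complete bipartite graphs, or incidence graphs of projective planes or generalized quadrangles of order $p$. Their second singular value is at most $\sqrt{2/p}$. We use the following consequence of Oppenheim's theorem~\cite{Opp18} and~\cite[Theorem 7.1]{DD19}. For all $n$ and $\lambda$ there is $\lambda'>0$ such that an $(n+1)$-partite complex is $\lambda$-mixing, provided that all its links of positive dimension (including the complex itself) are connected and its one-dimensional links have second singular value at most $\lambda'$. So $\Gamma\backslash\mathcal B$ is $\lambda$-mixing for large $p$, and hence so is $W$.

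(S2) Deleting $S_i$ cuts the diagram into $D$ intervals, each containing one main type. So the link of a face $x$ of type $S_i$ is a join of $D$ buildings. A uniform chamber of the link is an independent choice of a chamber in each factor. Let $y_j$ be the part of $y$ in the $j$-th factor.

(S3) This is Lemma~\ref{lem:fill}.

(S4) By Lemma~\ref{lem:sc}, $Y^I$ is the quotient of a simply connected complex by a free action of $\Gamma$. So its fundamental group is $\Gamma$. The same holds for $X$.
\end{proof}

\section{Sampling from a Product}\label{app:dense}

\begin{lemma}\label{lem:dense}
Let $a_1,\dots,a_D$ be independent random vertices of $D$ different colors, where $D\ge4k^2$, and put $\sigma=\{a_1,\dots,a_D\}$. Every constraint system of arity $k\ge2$ with $s$ labels on the resulting complex satisfies
\[
\E_\sigma\val(\Phi\mid\sigma)\le\val(\Phi)+k^2D^{-1/2}+k\sqrt{2\ln s}\;D^{-1/4}.
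\]
\end{lemma}

\begin{proof}
Let $(\alpha_1,\dots,\alpha_D)$ be an optimal labeling of $\sigma$, chosen as a function of $\sigma$, and put $Z_j=(a_j,\alpha_j)$. For a permutation $\pi$ of the colors put $W_t=(Z_{\pi(1)},\dots,Z_{\pi(t)})$. Define
\[
h_t=\E_\pi\big[H(Z_{\pi(t+1)}\mid W_t)-H(a_{\pi(t+1)})\big],
\]
where $\pi$ is uniform. This sequence is nonincreasing, and $h_0\le\ln s$.

The $a_j$ are independent and $W_t$ contains only $t$ labels. So the mutual informations $I(a_j;W_t)$, over the remaining $D-t$ colors, sum to at most $t\ln s$. Thus
\begin{equation}\label{eq:info}
\E_\pi I(a_{\pi(t+1)};W_t)\le\frac{t\ln s}{D-t}.
\end{equation}
In particular $h_t\ge-\ln s$ for $t\le D/2$. Put $n=\lfloor\sqrt D\rfloor$, so that $nk\le D/2$. Then some $t\in\{0,k,\dots,(n-1)k\}$ has $h_t-h_{t+k}\le2\ln s/n$.

Given the first $t$ colors and $W_t$, label all vertices independently as follows. A vertex $a$ of a remaining color $j$ gets a label drawn from the distribution of $\alpha_j$ given $W_t$ and $a_j=a$. Where this is undefined, and on the first $t$ colors, use any label. The expected payoff of this labeling is at most $\val(\Phi)$.

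Let $S=\{\pi(t+1),\dots,\pi(t+k)\}$. Compare the true distribution of $(Z_j)_{j\in S}$ given $W_t$ with that of fresh vertices of these colors, labeled by the rule above. The expected relative entropy is
\[
\sum_{i=0}^{k-1}(h_t-h_{t+i})+k\,\E_\pi I(a_{\pi(t+1)};W_t)\le2k\ln s\Big(\frac1n+\frac{nk}D\Big)\le\frac{4k^2\ln s}{\sqrt D},
\]
by the choice of $t$ and~\eqref{eq:info}. By Pinsker's inequality, the two expected payoffs on $S$ differ by at most $k\sqrt{2\ln s}\,D^{-1/4}$.

The true expected payoff is $\E_\sigma\val(\Phi\mid\sigma)$. Finally, $S$ is uniform among the sets of $k$ colors that avoid the first $t$ colors. A uniform set of $k$ colors avoids them except with probability at most $kt/D\le k^2D^{-1/2}$.
\end{proof}

\end{document}
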